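\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\DD{\mathbb{D}}
\def\dd{\mathrm{d}}
\def\eps{\varepsilon}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pop}{pop}

\begin{document}

\title{Braids on surfaces and a formula for the Hofer norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every closed surface the Hofer norm is a scaling limit of word norms on braid groups. A Hamiltonian isotopy moves $n$ evenly spread points along a braid. The word length of this braid, divided by $n$, converges to the Hofer norm, and the length of its shortest factorization into positive half twists, divided by $2n^2$, converges to the one-sided Hofer norm. As a consequence we describe all Hofer-Lipschitz homogeneous quasimorphisms in terms of braid groups.
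\end{abstract}

\maketitle

\section{Introduction and results}

Let $(\Sigma,\omega)$ be a closed connected symplectic surface of area $1$, and let $G$ be the universal cover of $\Ham(\Sigma)$. The two groups coincide unless $\Sigma$ is the sphere, where $G$ is a double cover. The Hofer norm \cite{Ho} of $\phi\in G$ and its negative part are
\[
 \|\phi\|=\inf_H\int_0^1(\max H_t-\min H_t)\,\dd t,\qquad
 \|\phi\|_-=\inf_H\int_0^1\Big(\int_\Sigma H_t\,\omega-\min H_t\Big)\dd t,
\]
where $H$ runs over the Hamiltonians generating $\phi$. The positive part is $\|\phi^{-1}\|_-$. On $\Ham(S^2)$ one takes the minimum over the two lifts. Every generating Hamiltonian gives an upper bound. Lower bounds come from special invariants, mostly of Floer-theoretic origin, and none of these is known to compute the norm in general.

One may hope to read the norm from the topology of orbits. On the disk, the average linking number of two orbits is the Calabi invariant \cite{Fa,GG1}, which bounds the norm from below. Gambaudo and Ghys \cite{GG2} generalized this by averaging a quasimorphism of the braid group over $n$-tuples of orbits. However, Khanevsky \cite{Kh1} showed that if the braid quasimorphism is not a homomorphism, the resulting function is not even continuous in the Hofer metric. We show that the situation changes when the number of orbits tends to infinity. In the limit, the braid determines the Hofer norm exactly.

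\medskip

Let $P\subset\Sigma$ be a set of $n$ marked points, and let $B_n$ be the braid group of $\Sigma$ based at $P$. Let $W\subset\Sigma$ be a compact subsurface, possibly disconnected, each of whose boundary circles contains a marked point. The \emph{shift} $s_W\in B_n$ moves every marked point of $\partial W$ along the oriented boundary to the next marked point, and keeps the other points still. For example, a \emph{positive half twist} is a shift along a disk that contains exactly two marked points, both on its boundary. The set of shifts is invariant under conjugation and inversion. Denote by $B_n^0$ the subgroup it generates and by $|\beta|$ the word norm. Denote by $\ell(\beta)$ the least number of positive half twists whose product is $\beta$.

Fix a Riemannian metric and put $\delta=n^{-1/2}$. A sequence of $n$-point sets $P=P_n$ is \emph{uniform} if there is a constant $C$ with two properties. The points of $P$ are at least $\delta/C$ apart, and $\Sigma$ has a measurable partition into sets $A_p$, $p\in P$, of area $1/n$, with $A_p$ within distance $C\delta$ of $p$. Such sets exist for all large $n$ \cite{GL}, and we fix any uniform sequence.

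A \emph{motion} is a path of configurations parametrized by $[0,1]$. A motion, depending on $n$, is \emph{tame} if the points move with speed $O(\delta)$ and stay at least a constant multiple of $\delta$ apart. A \emph{closing} for $\phi\in G$ is a tame motion from $\phi(P)$ to $P$ which completes the trajectories of $P$ to a null-homologous $1$-cycle in $\Sigma$. We will see that closings always exist. Choose any, and let $\beta_n(\phi)\in B_n$ be the resulting braid.

\begin{thm}\label{T:main}
For every $\phi\in G$ the braid $\beta_n(\phi)$ lies in $B_n^0$ for large $n$, and
\[
 \|\phi\|=\lim_{n\to\infty}\frac{|\beta_n(\phi)|}{n}.
\]
Moreover, $\|\phi\|\le |\beta_n(\phi)|/n+O(n^{-1/2})$.
\end{thm}

\begin{thm}\label{T:pos}
For every $\phi\in G$,
\[
 \|\phi\|_-=\lim_{n\to\infty}\frac{\ell(\beta_n(\phi))}{2n^2}.
\]
Moreover, $\|\phi\|_-\le \ell(\beta_n(\phi))/2n^2+O(n^{-1/2})$.
\end{thm}

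The quantities $|\cdot|$ and $\ell$ involve neither Hamiltonians nor an area form. Thus every lower bound for the Hofer norm of a surface is equivalent to a statement about factorizations of braids. Products of positive half twists are the quasipositive braids of Rudolph \cite{Ru}, the braids cut out by complex curves. Theorem~\ref{T:pos} says that, in the limit, quasipositivity captures all obstructions to generating $\phi$ by a mean-zero Hamiltonian with a given lower bound.

Next we determine which quasimorphisms are compatible with the Hofer metric. As in the Gambaudo--Ghys construction, they come from braid groups, but the number of strands has to grow.

\begin{thm}\label{T:qm}
\begin{enumerate}
\item[(a)] Let $r_n:B_n^0\to\RR$ be homogeneous quasimorphisms with defects $O(n)$ which are $L$-Lipschitz in the word metric. Then the limit
\[
 \rho(\phi)=\lim_{n}\frac{r_n(\beta_n(\phi))}{n}
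\]
along any non-principal ultrafilter does not depend on the closings. It is a homogeneous quasimorphism on $G$ which is $L$-Lipschitz in the Hofer metric.
\item[(b)] Every Hofer-Lipschitz homogeneous quasimorphism $\rho$ on $G$ has this form, with an ordinary limit. If $\rho$ is $L$-Lipschitz, the $r_n$ can be chosen $(L+O(1/n))$-Lipschitz.
\end{enumerate}
\end{thm}

Hofer-Lipschitz quasimorphisms were first constructed by Entov and Polterovich \cite{EP}. Further ones come from Lagrangian links, whose spectral invariants converge to the Calabi invariant as the number of circles grows \cite{CGHMSS}. The Hofer energy needed to move disks along prescribed trajectories or braids was studied by Le Roux \cite{LR}, Khanevsky \cite{Kh2}, Morabito \cite{Mo}, Chen \cite{Ch} and Morabito--Trifa \cite{MT}. Stability of braids under Hofer-small perturbations was proved by Alves--Meiwes \cite{AM}; see also \cite{Gr}.

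The closest result is due to Polterovich and Shelukhin \cite{PS}. They associate braids on four strands in $S^2$ with Floer chords, and show that the braids of two Hamiltonians differ by a number of half twists bounded by a multiple of the Hofer distance. This settles the equator conjecture. All these works on braids give inequalities for a fixed collection of strands. To our knowledge, no formula for the Hofer norm in terms of braids was known on any surface.

Our proofs use no holomorphic curves. In Section~\ref{S:upper} we convert level sets of a Hamiltonian into shifts. In Section~\ref{S:lower} we go back: we concentrate almost all the area at the marked points, so that a shift costs energy $1/n$, and we show that this barely moves $\phi$ in the Hofer metric. Several ingredients are borrowed. Closing orbits by short paths goes back to Lax \cite{La}. The locality argument of Section~\ref{S:upper} is modeled on the index theory of cellular automata \cite{GNVW}. Concentrating the area is a two-dimensional version of inflation \cite{LM2}. The total framing adapts a construction of Py \cite{Py}, and Lemma~\ref{L:twists} is a form of Sikorav's trick \cite{Si}.

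\section{Preliminaries}\label{S:prelim}

We write $\chi=\chi(\Sigma)$ and use the convention $\iota_{X_H}\omega=\dd H$, so a nonnegative bump rotates counterclockwise. Motions and braids are composed from right to left. Motions and Hamiltonians are piecewise smooth in time. Throughout, $n$ is large and the constants in $O(\cdot)$ do not depend on $n$.

The Hofer metric is $d_H(\phi,\psi)=\|\phi\psi^{-1}\|$. Both $\|\cdot\|$ and $\|\cdot\|_-$ are subadditive and conjugation invariant, and $\|\cdot\|_-\le\|\cdot\|$. The map $\pi_1\Ham(\Sigma)\to\pi_1\Diff_0(\Sigma)$ is injective, so we regard $G$ as a subgroup of the universal cover of $\Diff_0(\Sigma)$.

Let $\DD(r)\subset\RR^2$ be the disk of radius $r$. For each $p\in P$ choose an area-preserving chart $e_p$ with $e_p(0)=p$ which is a translate of one of finitely many fixed Darboux charts. A \emph{frame} is a tangent direction, and we give $p$ the frame of the first axis of $e_p$. Let $FB_n$ be the fundamental group of the space of unordered framed configurations. For a framed motion, tameness also requires the frames to turn with speed $O(1)$.

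The kernel of $FB_n\to B_n$ is generated by the commuting \emph{twists} $T_p$, which turn one frame once counterclockwise. Conjugation permutes the twists. We write $T^v=\prod T_p^{v_p}$ for $v\in\ZZ^P$.

Suppose the frames on $\partial W$ are positively tangent to $\partial W$. Moving them as tangent directions defines the \emph{framed shift} $\tilde s_W$. Every shift lifts to a framed one after $\partial W$ is bent near the marked points. The twist $T_p$ is the framed shift along a small disk with $p$ on its boundary. So the preimage $FB_n^0$ of $B_n^0$ is generated by framed shifts.

A \emph{layer} is a framed shift along a disjoint union of disks, each containing one or two marked points, all on its boundary. The inverse of such a shift is also called a layer. Conjugates of layers are layers.

\begin{lem}\label{L:local}
A tame loop of framed configurations supported in disjoint balls of radius $O(\delta)$ is a product of $O(1)$ layers.
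\end{lem}
\begin{proof}
Each ball contains $O(1)$ points. Rescale the balls by $1/\delta$ in charts. The loops become uniformly Lipschitz and stay in a compact part of the space of framed configurations in the plane. By the Arzel\`a--Ascoli theorem they fall into finitely many free homotopy classes. The framed braid group of a disk is generated by the layers that consist of one disk, and this generating set is conjugation invariant. So each ball contributes a word of bounded length in such layers, supported in that ball. The $k$-th letters of all these words make up at most two layers.
\end{proof}

If $W$ has $k\ge1$ boundary circles, then $W$ and its complement have at most $k$ components each, none of them closed. Hence
\begin{equation}\label{E:chi}
 \chi-k\le\chi(W)\le k.
\end{equation}

\begin{lem}\label{L:positive}
If every component of $W$ has at least two marked points on its boundary, then $\ell(s_W)\le 2\,\#(P\cap W)+|\chi|$. The braid underlying any layer has $\ell\le 2n+|\chi|$.
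\end{lem}
\begin{proof}
Let $V$ be a component with $m\ge2$ marked points on the boundary and $j$ in the interior. There is an orientation-preserving simple branched cover $\pi$ from $V$ to the unit disk with $\pi^{-1}(1)=P\cap\partial V$. To build it, take one disk for each boundary circle, covering with the required degree. Then connect the disks and add handles by gluing pairs of sheets along slits. There are $m-\chi(V)$ branch values. We may assume that the interior marked points have distinct regular images.

Consider the configurations $\pi^{-1}(z)\cup(P\setminus\partial V)$. As $z$ goes around the unit circle they trace $s_V$. A small loop around a branch value gives a positive half twist, and a small loop around the image of an interior marked point gives the square of one. Thus $\ell(s_V)\le m-\chi(V)+2j$. Sum over the components and use \eqref{E:chi}.

In a layer, the disks with one marked point do not affect the unframed braid. Discard them, and apply the first statement to the union of the other disks or to its connected complement.
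\end{proof}

\begin{lem}\label{L:forms}
There is $c>0$ and, for $0<r\le c\delta$, there are smooth forms $\nu^r=\sum_p\nu_p^r$ and $\lambda^r$ with the following properties.
\begin{itemize}
\item $\nu_p^r\ge0$ has integral $1/n$ and is supported in $e_p(\DD(r))$. The form $e_p^*\nu_p^r$ is rotation invariant and independent of $p$.
\item $\dd\lambda^r=\nu^r-\omega$.
\item For $r<r'$, the form $\lambda^r-\lambda^{r'}$ is supported in the disks $e_p(\DD(r'))$ and is the same in all the charts $e_p$.
\item If $r/\delta$ is constant, then $|\nu^r|=O(1)$ and $|\lambda^r|=O(\delta)$.
\end{itemize}
\end{lem}
\begin{proof}
Choose $c$ so that the disks of radius $c\delta$ are disjoint, and obtain $\nu_p^r$ by rescaling a fixed radial bump. Take a smooth partition of unity $\{\vartheta_a\}$ whose supports have diameter at most $\delta$, and set
\[
 w_p=\sum_a\vartheta_a\,\frac{\int_{A_p}\vartheta_a\omega}{\int_\Sigma\vartheta_a\omega}.
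\]
Then $w_p\ge 0$, $\sum w_p=1$ and $\int w_p\omega=1/n$. The form $\nu_p^{c\delta}-w_p\omega$ is bounded, has zero integral and is supported in a coordinate square of side $O(\delta)$ around $p$. Integrating in one variable and then in the other gives a primitive of size $O(\delta)$ supported in this square. The squares have bounded overlap. Let $\lambda^{c\delta}$ be the sum of these primitives. To get $\lambda^r$, add in each disk the compactly supported primitive of $\nu_p^r-\nu_p^{c\delta}$ which is a radial function times the angular form.
\end{proof}

The next lemma absorbs a closing into the isotopy.

\begin{lem}\label{L:straight}
Given $\phi\in G$ and a closing, there are a constant $c'>0$ and a Hamiltonian $H'_t=O(\delta^2)$, bounded in $C^2(\Sigma)$, with the following properties. Its flow moves $\phi(P)$ along a motion homotopic to the closing. The composition $\psi=\phi_{H'}^1\phi$ permutes the charts $e_p|_{\DD(c'\delta)}$.
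\end{lem}
\begin{proof}
Suppose the closing takes $\phi(p)$ to $p'$, and work in a Darboux chart containing this strand. Write $\phi e_p(z)=x+f(z)$ with $f(0)=0$. Deform this embedding to an affine one through $x+f(sz)/s$. Next translate it along the strand, while its linear part follows a bounded path in $SL(2,\RR)$ to $De_{p'}(0)$. Finally deform it to $e_{p'}$ by reversing the first procedure. Do this simultaneously for all $p$.

By tameness, the images of $\DD(2c'\delta)$ stay disjoint if $c'$ is small. On each image the velocity field is $O(\delta)$ and has derivative $O(1)$. So its Hamiltonian, normalized to vanish at the center, is $O(\delta^2)$. Cut it off outside the image of $\DD(c'\delta)$. A cutoff at scale $\delta$ preserves the bounds.
\end{proof}

\section{From Hamiltonians to braids}\label{S:upper}

\subsection{The factorization}

\begin{prop}\label{P:upper}
For each $n$ let $\psi_t$, $0\le t\le1$, be a Hamiltonian isotopy. Assume its Hamiltonians $H_t$ are bounded in $C^2(\Sigma)$ uniformly in $t$ and $n$.
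\begin{enumerate}
\item[(a)] There is a tame motion which closes the trajectories of $P$ to a null-homologous cycle.
\item[(b)] Suppose that $\psi_1$ preserves the framed configuration $P$ and that its framed braid $b$ is null-homologous. Then $b$ is a product, in some order, of $O(\sqrt n)$ layers and of framed shifts along surfaces $W_1,\dots,W_N$. Each boundary circle of each $W_i$ contains at least two marked points, and
\begin{align*}
 N&\le n\int_0^1(\max H_t-\min H_t)\,\dd t+O(\sqrt n),\\
 \sum_i\#(P\cap W_i)&\le n^2\int_0^1\Big(\int_\Sigma H_t\omega-\min H_t\Big)\dd t+O(n^{3/2}),\\
 \sum_i\#(P\cap\partial W_i)&=O(n^{3/2}).
\end{align*}
\end{enumerate}
\end{prop}

We cut time into about $\sqrt n$ intervals and close the braid at each division point in a standard way. Each interval will contribute shifts along the level curves of an integer approximation to $n\int H_t\,\dd t$, together with $O(1)$ layers.

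\subsection{Proof of the proposition}

We use a large parameter $K$, to be fixed in Step III. Until then the constants do not depend on $K$, unless we write $O_K$.

\medskip
\underline{Step I: the grid.}
Fix a smooth triangulation of $\Sigma$, with each triangle parametrized by an equilateral one. Subdivide each triangle into $\lfloor 1/(K\delta)\rfloor^2$ congruent triangles, called \emph{cells}. Let $D=O(K\delta)$ be the largest diameter of a cell. Assign every point of $\Sigma$ to one cell containing it. By uniformity, for large $K$ each cell has at least $c_0K^2$ points of $P$, where $c_0>0$ is a constant.

Let $\Gamma$ be the dual trivalent graph. Its vertices are the barycenters of the cells, and each of its edges crosses one side. The numbers of points of a configuration $Q$ in the cells form a $0$-chain $\pop(Q)$ on $\Gamma$. The faces of $\Gamma$ correspond to the vertices of the triangulation, so a function $g$ on these vertices is a $2$-chain. The coefficient of $\partial g$ on an oriented edge is the value of $g$ on its left minus the value on its right. We measure chains by their largest coefficient.

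Put $M=\lceil1/\delta\rceil$, $t_j=j/M$ and $Q_j=\psi_{t_j}(P)$. The maps $\psi_t$ are uniformly bi-Lipschitz, so the framed motion $\mu_j$ from $Q_j$ to $Q_{j+1}$ is tame. Cut it into $O(1)$ rounds, in each of which every point moves less than a tenth of the minimal separation. Within a round the points can be moved independently. Record each such move by a simple path in $\Gamma$ from the old cell to the new one, crossing only sides within $O(\delta)$ of the point. Let $f_j$ be the sum of these paths, so that $\partial f_j=\pop(Q_{j+1})-\pop(Q_j)$. Only $O(K)$ points are within $O(\delta)$ of a given side. Hence $f_j$ and all its partial sums are $O(K)$.

\medskip
\underline{Step II: the flux.}
We claim that there are integer functions $g_j$ on the vertices of the triangulation such that
\begin{equation}\label{E:flux}
 g_j=n\int_{t_j}^{t_{j+1}}H_t\,\dd t+O_K(1),\qquad
 c_j:=\sum_{i<j}(f_i-\partial g_i)=O(K).
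\end{equation}

First replace the points by the smooth measure $n\nu$, where $\nu=\nu^{c\delta}$ and $\lambda=\lambda^{c\delta}$ come from Lemma~\ref{L:forms}. Let $X_t$ generate $\psi_t$. Put $\lambda_t=\psi_{t*}\lambda=O(\delta)$ and $\nu_t=\psi_{t*}\nu=\omega+\dd\lambda_t$. Cartan's formula gives
\[
 \iota_{X_t}\nu_t=\dd\big(H_t-\lambda_t(X_t)\big)-\partial_t\lambda_t .
\]
Let $F_t$ be the real $1$-chain recording the flow of $n\nu_s$, $0\le s\le t$, across the sides. Integrate the identity over a side and over time. Since sides have length $O(K\delta)$, we get
\[
 F_t=\partial G_t+O(K),\qquad G_t=n\int_0^t\big(H_s-\lambda_s(X_s)\big)\dd s .
\]
Note that $G_{t_{j+1}}-G_{t_j}=n\int_{t_j}^{t_{j+1}}H_t\,\dd t+O(1)$.

Now compare the measure with the points. For $x$ in the support of $\psi_{t_j*}\nu_p$, join the cell of $x$ to the cell of $\psi_{t_j}(p)$ by a simple path in $\Gamma$ crossing only sides within $O(\delta)$ of $\psi_{t_j}(p)$. Let $a_{j,p}$ be the average of these paths with respect to $n\psi_{t_j*}\nu_p$. As in Step I, $a_j=\sum_pa_{j,p}=O(K)$.

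Let $f_{j,p}$ be the contribution of $p$ to $f_j$, and let $F_{j,p}$ be the contribution of $\nu_p$ to $F_{t_{j+1}}-F_{t_j}$. The chain
\[
 f_{j,p}-F_{j,p}+a_{j,p}-a_{j+1,p}
\]
is a cycle with bounded coefficients, supported in a ball of radius $O(K\delta)$ around $\psi_{t_j}(p)$. So it bounds a $2$-chain of size $O_K(1)$ supported in such a ball. The sum $u_j$ of these $2$-chains over $p$ is $O_K(1)$. Summing over time,
\[
 \sum_{i<j}f_i=F_{t_j}+a_j-a_0+\partial\sum_{i<j}u_i
 =\partial\Big(G_{t_j}+\sum_{i<j}u_i\Big)+O(K).
\]
Let $\gamma_j$ be the integer part of the function in the last brackets. Then $g_j=\gamma_{j+1}-\gamma_j$ satisfies \eqref{E:flux}.

\medskip
\underline{Step III: standard closings.}
Choose $C_0$, independent of $K$, such that $C_0K$ bounds all $c_j$ and all partial sums of each $f_j$. Then $|\partial g_j|\le3C_0K$. Fix $K$ so large that $c_0K^2>15C_0K+1$ and that the $O(\delta)$ distances in Step I are smaller than $D$. From now on constants may depend on $K$.

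A \emph{state} is a pair $(Q,c)$. Here $Q$ is a framed configuration whose points are at least a constant multiple of $\delta$ apart, and $c$ is an integer $1$-chain with
\[
 \partial c=\pop(Q)-\pop(P),\qquad |c|\le5C_0K .
\]
For every $k\ge1$ fix a \emph{standard} framed configuration of $k$ points in the interior of the model triangle, which contains the barycenter and is otherwise disjoint from $\Gamma$. Let $P^*$ be the configuration that is standard in each cell and has $\pop(P^*)=\pop(P)$. For each state we define a tame motion $\kappa(Q,c)$ from $Q$ to $P^*$ in six rounds.

In the first round, bring the points of each cell to standard position. If they are already there, do nothing. Otherwise contract them halfway towards the barycenter, and continue by a motion in the interior of the cell. Choose this motion depending only on the points of that cell; by compactness it can be taken tame. The contraction moves points away from the sides at a definite speed. So these motions can be performed in any subset of the cells and remain tame.

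Next color the edges of $\Gamma$ with five colors so that adjacent edges differ, and use one round for each color. For each edge $e$ of that color, move $c(e)$ points backwards across $e$, from standard positions to standard positions, inside the two cells of $e$. This motion is taken from a fixed finite list. It depends only on $c(e)$ and on the two populations, and is constant if $c(e)=0$. Populations never drop below $c_0K^2-15C_0K>1$, so the transfers are possible. Note that $\kappa(P^*,0)$ is constant.

\medskip
\underline{Step IV: locality.}
By a \emph{piece} we mean a tame motion together with a change of the chain $c$, both supported within distance $3D$ of a point, called its center. A \emph{round} is a family of pieces which can be performed independently, with $O(1)$ centers in any ball of radius $D$. The rounds of $\mu_j$ and of $\kappa(Q,c)$ have this form, if each piece adds to $c$ the paths along which it moves points between cells.

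\smallskip
\emph{Claim. Let $\mu$ lead from a state $(Q,c)$ to a state $(Q',c')$ in $O(1)$ rounds. Suppose that performing any part of a round results in a state. Then the loop $\kappa(Q',c')\,\mu\,\kappa(Q,c)^{-1}$ is a product of $O(1)$ layers.}
\smallskip

Split each round into $O(1)$ rounds whose centers are $100D$ apart. The loop is the product of the corresponding loops for these rounds, so we may assume that $\mu$ is one of them. Then $\mu$ and $c'-c$ are supported in the $3D$-neighborhood of the centers.

Compare the first rounds of $\kappa(Q,c)$ and $\kappa(Q',c')$. Their pieces agree in the cells that miss this neighborhood. These pieces commute with everything that lies between them in the loop, so they cancel. What remains of the two first rounds and of $\mu$ is supported in the $4D$-neighborhood of the centers. Repeat this for the five transfer rounds. Each time the distant pieces agree and cancel, and the support grows by at most $2D$. Thus the loop is homotopic to a tame loop supported in the disjoint balls of radius $20D$ around the centers. Lemma~\ref{L:local} proves the claim.

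\medskip
\underline{Step V: level curves.}
Fix $j$. For $\min g_j<i\le\max g_j$, let $U_i$ be the union of the closed faces of $\Gamma$ on which $g_j\ge i$. Since $\Gamma$ is trivalent, $U_i$ is a subsurface bounded by simple cycles of $\Gamma$. Each cycle contains at least three points of $P^*$. Moreover $\partial g_j=\sum_i\partial U_i$, with no cancellation. Bend the cycles near the barycenters, in one of finitely many ways, to make them tangent to the frames.

Let $\sigma_j$ be the product of the framed shifts along the $U_i$, based at $P^*$. We order the factors by the residue of $i$ modulo a fixed integer greater than $3C_0K$. For indices with the same residue the curves $\partial U_i$ are disjoint. All their shifts can therefore be performed in two rounds: each moving point first travels just into the next cell, and then to its barycenter. So $\sigma_j$ consists of $O(1)$ rounds, and it adds $\partial g_j$ to the chain.

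Now follow the path of states
\[
 (P^*,0)\xrightarrow{\ \sigma_j^{-1}\ }(P^*,-\partial g_j)
 \xrightarrow{\ \kappa(Q_j,c_j)^{-1}\ }(Q_j,c_j-\partial g_j)
 \xrightarrow{\ \mu_j\ }(Q_{j+1},c_{j+1}).
\]
All intermediate chains are bounded by $5C_0K$. By Step IV,
\begin{equation}\label{E:step}
 \kappa(Q_{j+1},c_{j+1})\,\mu_j\,\kappa(Q_j,c_j)^{-1}=(\text{a product of $O(1)$ layers})\cdot\sigma_j .
\end{equation}

We count the factors of $\sigma_j$ using \eqref{E:flux}. Their number is
\[
 \max g_j-\min g_j\le n\int_{t_j}^{t_{j+1}}(\max H_t-\min H_t)\,\dd t+O(1).
\]
A point of $P^*$ lies on $O(1)$ of the curves $\partial U_i$. It lies in $g_j(a)-\min g_j+O(1)$ of the surfaces $U_i$, where $a$ is any vertex of its cell. Match the points of $P^*$ with those of $P$ within each cell. If the point corresponds to $p$, then $H_t(a)=n\int_{A_p}H_t\omega+O(\delta)$. Hence
\[
 \sum_i\#(P^*\cap U_i)\le n^2\int_{t_j}^{t_{j+1}}\Big(\int_\Sigma H_t\omega-\min H_t\Big)\dd t+O(n).
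\]

\medskip
\underline{Step VI: conclusion.}
The motion $\kappa(P,0)^{-1}\kappa(Q_M,c_M)$ is tame and leads from $\psi_1(P)$ to $P$. It closes the trajectories to a cycle homologous to $\sum_jf_j-c_M=\partial\gamma_M$. This proves (a).

In case (b) we have $Q_M=P$, and $c_M$ is a null-homologous cycle. So $c_M=\partial g_M$ for an integer function $g_M$. Since $c_M$ is bounded, $\max g_M-\min g_M=O(\sqrt n)$. Apply \eqref{E:step} once more, with $\mu_M$ constant and $c_{M+1}=0$. This extra step contributes $O(1)$ layers and $O(\sqrt n)$ shifts, with $O(n)$ boundary points in total.

The product of the left sides of \eqref{E:step} over $0\le j\le M$ is $\kappa(P,0)\,b\,\kappa(P,0)^{-1}$. Conjugation preserves layers, framed shifts and the numbers of marked points involved. Summing the estimates over the $O(\sqrt n)$ steps proves (b). \qed

\section{From braids to Hamiltonians}\label{S:lower}

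In the first three subsections $n$ is fixed, and $o(1)$ refers to a parameter $\eps\to0$.

\subsection{Concentrating the area}

Let $\cS\subset G$ be the subgroup of elements whose endpoint permutes the germs of the charts $e_p$ and whose framed braid lies in $FB_n^0$. Taking the framed braid is a homomorphism $\cS\to FB_n^0$. All these braids are null-homologous, because shifts are. Consider the area form
\[
 \Omega_\eps=\eps\omega+(1-\eps)\nu^\eps .
\]
Each $\psi\in\cS$ preserves $\nu^\eps$ and $\Omega_\eps$ once $\eps$ is small enough.

Put $\omega_s=\omega+s\,\dd\lambda^\eps$ for $0\le s\le1-\eps$. Let $\zeta_s$ be the Moser isotopy generated by the fields $Y_s$ with $\iota_{Y_s}\omega_s=-\lambda^\eps$, so that $\zeta_s^*\omega_s=\omega$. Define
\[
 \Phi_\eps(\psi)=\zeta_{1-\eps}^{-1}\,\psi\,\zeta_{1-\eps}.
\]
This map respects products.

\begin{lem}\label{L:transfer}
Let $\psi\in\cS$ permute the charts $e_p|_{\DD(r)}$, where $\eps<r\le c\delta$. Then $\Phi_\eps(\psi)\in G$ and
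\[
 d_H(\psi,\Phi_\eps(\psi))\le\diam(\Sigma)\cdot\max|\psi^*\lambda^r-\lambda^r|.
\]
\end{lem}
\begin{proof}
By Lemma~\ref{L:forms}, $\psi^*\lambda^\eps-\lambda^\eps=\psi^*\lambda^r-\lambda^r$. This form is closed, and we claim that it is exact. Take a loop $\gamma$ avoiding the disks of radius $r$. The integral over $\gamma$ equals the integral of $\nu^r-\omega$ over the cylinder $\psi_t(\gamma)$. The integral of $\omega$ vanishes, since the isotopy is Hamiltonian. Up to sign, the integral of $n\nu^r$ is the intersection number of $\gamma$ with the cycle $\psi_t^{-1}(P)$. It vanishes because the braid is null-homologous.

So $\psi^*\lambda^\eps-\lambda^\eps=\dd S$ for a function $S$. The map $\psi$ preserves every $\omega_s$. The path $\zeta_s^{-1}\psi\zeta_s$ is generated by the fields $\zeta_s^*(\psi_*Y_s-Y_s)$, and
\[
 \iota_{\psi_*Y_s-Y_s}\,\omega_s=\lambda^\eps-\psi_*\lambda^\eps=\dd(S\circ\psi^{-1}).
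\]
Hence the path is Hamiltonian, and its Hofer length is at most $\max S-\min S$.
\end{proof}

In particular, $\psi$ is represented by an $\Omega_\eps$-Hamiltonian isotopy. If $F_t$ generates any such isotopy, then $F_t\circ\zeta_{1-\eps}$ generates $\Phi_\eps(\psi)$. So the norms of $\Phi_\eps(\psi)$ are the norms of $\psi$ with respect to $\Omega_\eps$.

\subsection{The total framing}

A relation between braids lifts to framed braids only up to twists, and we need to count them. Let $\alpha$ be a connection form on the circle bundle of frames, with angles measured in full turns, such that $\dd\alpha=-\chi\,\Omega_\eps$. The Gauss--Bonnet formula says that the integral of $\alpha$ over the tangent lift of $\partial W$ is $\chi(W)-\chi\,\Omega_\eps(W)$.

Represent $\psi\in\cS$ by an $\Omega_\eps$-Hamiltonian isotopy $\psi_t$ whose Hamiltonians $F_t$ have mean zero. Let $\xi_p$ be the path of the frame of $p$, and set
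\[
 R_\eps(\psi)=\sum_{p\in P}\Big(\int_{\xi_p}\alpha-\chi\int_0^1F_t(\psi_t(p))\,\dd t\Big).
\]
Suppose the isotopy is deformed with fixed endpoints, and the trajectory of $p$ sweeps out area $A$. The first integral changes by $-\chi A$. The second changes by $-A$, by the standard homotopy invariance of the action for normalized Hamiltonians. Thus $R_\eps$ is well defined. It is additive under products, because $\psi$ permutes the frames.

\begin{lem}\label{L:trivial}
If $\psi\in\cS$ has trivial framed braid, then $\|\Phi_\eps(\psi)\|=o(1)$ and $R_\eps(\psi)=o(1)$.
\end{lem}
\begin{proof}
Consider $n$-tuples of germs of area-preserving embeddings $(\RR^2,0)\to\Sigma$ with distinct centers. By linearization, they have the weak homotopy type of the space of ordered framed configurations. So the loop $(\psi_te_p)_{p\in P}$ is contractible. Extend a contraction by Hamiltonian isotopies, depending smoothly on $t$. This deforms $\psi_t$, with fixed endpoints, to a Hamiltonian isotopy that is the identity near $P$. Its Hamiltonians $H_t$ are locally constant near $P$. For small $\eps$ the same isotopy is generated with respect to $\Omega_\eps$ by $\eps H_t$, and the frames do not move.
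\end{proof}

\subsection{The cost of a generator}

Put $\tau=1-\chi/2n$.

\begin{lem}\label{L:models}
Let $\tilde s_W$ be a framed shift. There are elements $\psi_W,\theta_p\in\cS$ with framed braids $\tilde s_W$ and $T_p$ such that the following hold.
\begin{enumerate}
\item[(a)] Choose one marked point $p_i$ on each boundary circle of $W$, and numbers $k_i\in\{-1,0,1\}$. Then $\|\Phi_\eps(\psi_W\prod_i\theta_{p_i}^{k_i})\|\le 1/n+o(1)$.
\item[(b)] If $s_W$ is a positive half twist and $p\in P\cap\partial W$, then $\|\Phi_\eps(\psi_W\theta_p^{-1})\|_-\le 1/2n^2+o(1)$.
\item[(c)] $R_\eps(\theta_p)=\tau+o(1)$ and $|R_\eps(\psi_W)-\chi(W)|\le2|\chi|\,\#(P\cap W)/n+o(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
\underline{The shift.}
After an isotopy keeping the frames tangent, $\partial W$ follows the first axis of $e_p$ near each of its marked points. Around a boundary circle with $m$ marked points choose an annulus $(\RR/m\ZZ)\times(-\eta,\eta)$ with $\omega=\dd x\wedge\dd y$. We require that $W$ is given by $y\ge0$, that the marked points in the annulus are the points $(k,0)$ with $k$ an integer, and that near them the coordinates are translates of the charts $e_p$. For small $\eta$, the same for all circles, such disjoint annuli exist.

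Let $u(y)\in[0,1]$ equal $1$ for $|y|\le\eta/2$ and vanish near $\pm\eta$. Let $\psi_W$ be given by the flow of $u(y)\partial_x$ in all the annuli. This flow is Hamiltonian, with a Hamiltonian that is zero on the outer side of the annuli and constant on the inner side. Its framed braid is $\tilde s_W$. In each \emph{middle annulus} $|y|<\eta/2$, the time-one map is the unit translation.

The form $\Omega_\eps$ descends to the quotient of a middle annulus by the unit translation. This quotient contains one marked point and has area $a=1/n+o(1)$. By Moser's theorem it has coordinates $(x',y')\in(\RR/\ZZ)\times(0,a)$ with $\Omega_\eps=\dd x'\wedge\dd y'$, in which $\partial_{x'}=\partial_x$ near the boundary. We may take the field $\partial_{x'}$ conjugate to $\partial_x$ by a compactly supported diffeomorphism that is isotopic to the identity through such maps.

Lift $\partial_{x'}$ to the middle annulus and use it in place of $\partial_x$. This changes neither the time-one map nor the homotopy class of the isotopy. The new flow is $\Omega_\eps$-Hamiltonian. Its Hamiltonian $F$ is zero on the outer side, increases across each annulus, and equals $\max F=1/n+o(1)$ on the inner side. On the middle annuli $F=y'+F_0$, where $F_0\ge0$ is a constant of size $o(1)$. We are still free to change the coordinates $(x',y')$ by a compactly supported Hamiltonian diffeomorphism of the quotient annulus.

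\smallskip
\underline{The twist.}
Fix a small round disk around $p$ in the chart $e_p$. If $p\in\partial W$, take it so small that it embeds in the quotient annulus. Let $\theta_p$ be given by a flow rotating the concentric circles with a speed in $[0,1]$, equal to one turn near $p$ and to zero near the boundary. Let $a'=1/n+o(1)$ be the $\Omega_\eps$-area of the disk. With respect to $\Omega_\eps$ the flow has a Hamiltonian $h_p$ supported in the disk. On the circle enclosing $\Omega_\eps$-area $s$,
\[
 0\le h_p\le a'-s,\qquad h_p=a'-s+o(1).
\]
In particular $\int h_p\Omega_\eps=1/2n^2+o(1)$.

\smallskip
\underline{Proof of (a) and (b).}
For $p\in\partial W$ we have $a'<a$. There is an area-preserving embedding of the disk into the quotient annulus that sends the circle enclosing area $s$ into $\{y'>a'-s\}$, for every $s$. Indeed, the rectangle $(0,1)\times(a'-s,a)$ has area greater than $s$. So we can choose a smooth nested family of disks of area $s$ in these rectangles, round for small $s$, and map the concentric disks to them (see \cite{LM1} and \cite[Lemma 3.1.5]{Sch}).

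Any two area-preserving embeddings of a closed disk in an open annulus differ by a compactly supported Hamiltonian diffeomorphism. We may therefore choose the coordinates so that the disk around $p$ is embedded in this way. Then $0\le F-h_p\le F$. Alternatively, turn the embedding upside down, so that the circle lies in $\{y'<a-a'+s\}$. Then $F\le F+h_p\le\max F$.

Make the choice in the $i$-th annulus according to the sign of $k_i$, and put $h=\sum k_ih_{p_i}$. The isotopy $\phi_F^t\phi_h^t$ represents $\psi_W\prod\theta_{p_i}^{k_i}$. It is generated by $(F+h)\circ\phi_F^{-t}$, whose values lie in $[0,\max F]$. This proves (a).

For a half twist the middle annulus is a double cover of its quotient, and the rest of the support of $F$ has area $o(1)$. So $\int F\,\Omega_\eps=1/n^2+o(1)$. The Hamiltonian $F-h_p$ is nonnegative and has mean $1/2n^2+o(1)$. This proves (b).

\smallskip
\underline{Proof of (c).}
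Under $\theta_p$ only the frame of $p$ moves, and it makes one turn. Hence
\[
 R_\eps(\theta_p)=1-\chi\Big(h_p(p)-n\int h_p\Omega_\eps\Big)=\tau+o(1).
\]
Under the flow of $F$, the marked points of one annulus move along a single level circle. Their frames make a constant angle with it in the coordinates $(x',y')$. So the paths $\xi_p$ join into a loop homotopic, over this circle, to its tangent lift. The circles bound a surface $W'$ isotopic to $W$, and the other frames do not move. Thus
\[
 R_\eps(\psi_W)=\chi(W)-\chi\,\Omega_\eps(W')-\chi\Big(\sum_pF(p)-n\int F\,\Omega_\eps\Big).
\]
Each of the three numbers $\Omega_\eps(W')$, $\sum_pF(p)$ and $n\int F\,\Omega_\eps$ lies between $0$ and $\#(P\cap W)/n+o(1)$.
\end{proof}

By Lemma~\ref{L:models}, every $b\in FB_n^0$ is the framed braid of some $\psi\in\cS$. Fix a non-principal ultrafilter on a sequence $\eps\to0$ and define
\[
 \|b\|=\lim\|\Phi_\eps(\psi)\|,\qquad \|b\|_-=\lim\|\Phi_\eps(\psi)\|_-,\qquad R(b)=\lim R_\eps(\psi).
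\]
By Lemmas~\ref{L:trivial} and~\ref{L:models}, these limits are finite and do not depend on $\psi$. The first two are subadditive and conjugation invariant, and the first is symmetric. The map $R$ is a homomorphism with $R(T^v)=\tau\sum v_p$.

By \eqref{E:chi} we can choose the $k_i$ in Lemma~\ref{L:models} so that $|\chi(W)+\sum k_i|\le|\chi|$. Therefore every shift $s$ has a lift $\hat s\in FB_n^0$, and every positive half twist $\sigma$ has a lift $\check\sigma$, with
\begin{equation}\label{E:lifts}
 \|\hat s\|\le\frac1n,\quad R(\hat s)=O(1);\qquad
 \|\check\sigma\|_-\le\frac1{2n^2},\quad R(\check\sigma)=O(1/n).
\end{equation}
The constants here depend only on $\chi$.

\begin{lem}\label{L:twists}
For all $v\in\ZZ^P$ we have $\|T^v\|\le 4/n+|\sum v_p|/n^2$.
\end{lem}
\begin{proof}
If all entries of $v$ are $0$ or $1$, then $T^v$ is a framed shift, so $\|T^v\|\le1/n$. In general write $v=v'+v''$, where $v''$ has sum zero and the entries of $v'$ take at most two consecutive integer values. Then $\|T^{v'}\|\le(2+|\sum v_p|/n)/n$.

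Let $z$ be a framed shift along a disk that has all the marked points on its boundary. Conjugation by $z$ permutes the twists cyclically. Since $v''$ has sum zero, $T^{v''}=zT^wz^{-1}T^{-w}$ for some $w\in\ZZ^P$. By conjugation invariance, $\|T^{v''}\|\le2\|z\|\le2/n$.
\end{proof}

\subsection{Proofs of Theorems~\ref{T:main} and~\ref{T:pos}}

Let $H$ generate $\phi$. Closings exist by Proposition~\ref{P:upper}(a). Choose any, let $\psi$ be given by Lemma~\ref{L:straight}, and let $b$ be its framed braid. It is a lift of $\beta_n(\phi)$.

Apply Proposition~\ref{P:upper}(b) to the concatenation of $H$ and $H'$. Since $H'=O(\delta^2)$, we get $b\in FB_n^0$ and
\begin{equation}\label{E:up1}
 |\beta_n(\phi)|\le n\int_0^1(\max H_t-\min H_t)\,\dd t+O(\sqrt n).
\end{equation}
Together with Lemma~\ref{L:positive}, the same factorization gives
\begin{equation}\label{E:up2}
 \ell(\beta_n(\phi))\le 2n^2\int_0^1\Big(\int_\Sigma H_t\omega-\min H_t\Big)\dd t+O(n^{3/2}).
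\end{equation}
Since $H$ is arbitrary, the upper limits in the two theorems are at most $\|\phi\|$ and $\|\phi\|_-$.

The factorization also controls the framing. By Lemma~\ref{L:models}(c) and \eqref{E:chi}, a framed shift satisfies $|R(\tilde s_W)|\le\#(P\cap\partial W)+3|\chi|$. In particular $R=O(n)$ on layers. Hence
\begin{equation}\label{E:R}
 R(b)=O(n^{3/2}).
\end{equation}

The maps $\psi$ are uniformly Lipschitz and permute the charts on $\DD(r)$, with $r$ a constant multiple of $\delta$. By Lemma~\ref{L:forms}, $\psi^*\lambda^r-\lambda^r=O(\delta)$. Also $d_H(\phi,\psi)=O(\delta^2)$. So Lemma~\ref{L:transfer} gives, for all small $\eps$,
\begin{equation}\label{E:close}
 d_H(\phi,\Phi_\eps(\psi))=O(\delta).
\end{equation}
Therefore $\|\phi\|=\|b\|+O(\delta)$ and $\|\phi\|_-=\|b\|_-+O(\delta)$.

Now write $\beta_n(\phi)=s_1\cdots s_N$ as a product of $N=|\beta_n(\phi)|$ shifts. By \eqref{E:up1}, $N=O(n)$. We have
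\[
 b=\hat s_1\cdots\hat s_N\,T^v
\]
for some $v\in\ZZ^P$. Applying $R$ and using \eqref{E:lifts} and \eqref{E:R}, we find $\sum v_p=O(n^{3/2})$. Lemma~\ref{L:twists} gives $\|T^v\|=O(\delta)$, so
\[
 \|\phi\|\le\frac Nn+O(\delta).
\]
This proves Theorem~\ref{T:main}.

Similarly, write $\beta_n(\phi)=\sigma_1\cdots\sigma_\ell$ as a product of $\ell=\ell(\beta_n(\phi))$ positive half twists. By \eqref{E:up2}, $\ell=O(n^2)$. Then $b=\check\sigma_1\cdots\check\sigma_\ell\,T^v$. Since $R(\check\sigma_i)=O(1/n)$, we again have $\sum v_p=O(n^{3/2})$. Hence
\[
 \|\phi\|_-\le\frac{\ell}{2n^2}+\|T^v\|+O(\delta)=\frac{\ell}{2n^2}+O(\delta),
\]
which proves Theorem~\ref{T:pos}. \qed

\begin{rmk}
The formulas can be read in either direction. For instance, the nontrivial loop in $\Ham(S^2)$ has $\|\cdot\|=1$ and $\|\cdot\|_-=1/2$ (see \cite{Po}), and its braid is the full twist $\Delta^2$. So in the spherical braid group $|\Delta^2|=n+o(n)$ and $\ell(\Delta^2)=n^2+o(n^2)$. The usual factorization $\Delta^2=(\sigma_1\cdots\sigma_{n-1})^n$ is thus asymptotically optimal in both senses. We do not claim that $|\cdot|$ or $\ell$ is easy to compute in general.
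\end{rmk}

\section{Lipschitz quasimorphisms}\label{S:qm}

Recall that a function $r$ on a group is a \emph{quasimorphism} if its \emph{defect} $\sup|r(xy)-r(x)-r(y)|$ is finite. It is \emph{homogeneous} if $r(x^k)=kr(x)$ for all $k\in\ZZ$. A homogeneous quasimorphism is conjugation invariant and additive on commuting elements. If it vanishes on a normal subgroup, it descends to the quotient. In particular, homogeneous quasimorphisms on $G$ and on $\Ham(\Sigma)$ are the same thing.

\subsection{From braid groups to the Hamiltonian group}

We prove Theorem~\ref{T:qm}(a). Let $\kappa,\kappa'$ be closings for $\phi,\phi'$. Sliding $\kappa'$ along the isotopy of $\phi$ shows that $\beta_n(\phi)\beta_n(\phi')$ is the braid of $\phi\phi'$ closed by $\phi(\kappa')$ followed by $\kappa$. This motion is tame. So $\beta_n(\phi)\beta_n(\phi')$ is an admissible choice of $\beta_n(\phi\phi')$. In the same way, $\beta_n(\phi)^{-1}$ is an admissible choice of $\beta_n(\phi^{-1})$.

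It follows that two choices of $\beta_n(\phi)$ differ by a choice of $\beta_n(\mathrm{id})$. By \eqref{E:up1}, this braid has word norm $O(\sqrt n)$. Hence $\rho$ does not depend on the closings. It is finite, because $|r_n(\beta)|\le L|\beta|$. Using products and powers as the admissible choices, we see that $\rho$ is homogeneous and has bounded defect. Finally, by Theorem~\ref{T:main},
\[
 |\rho(\phi)-\rho(\phi')|\le L\lim_n\frac{|\beta_n(\phi)\beta_n(\phi')^{-1}|}{n}=L\,d_H(\phi,\phi').
\]

\subsection{From the Hamiltonian group to braid groups}

We prove Theorem~\ref{T:qm}(b). Let $\rho$ be $L$-Lipschitz. For $b\in FB_n^0$ represented by $\psi\in\cS$, set
\[
 \tilde r_n(b)=n\lim_{\eps\to0}\rho(\Phi_\eps(\psi)),
\]
with the ultrafilter of Section~\ref{S:lower}. By Lemma~\ref{L:trivial} and the Lipschitz property, this does not depend on $\psi$. It is a homogeneous quasimorphism whose defect is at most $n$ times that of $\rho$, and
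\[
 |\tilde r_n(bb')-\tilde r_n(b')|\le nL\|b\|.
\]

The twists commute and are conjugate to each other in $FB_n^0$. So $\tilde r_n(T^v)=q\sum v_p$ for some $q\in\RR$. The product of all the twists has norm at most $1/n$, which gives $|q|\le L/n$. The homogeneous quasimorphism
\[
 r_n=\tilde r_n-\frac q\tau R
\]
has the same defect as $\tilde r_n$ and vanishes on the kernel of $FB_n^0\to B_n^0$. It therefore descends to $B_n^0$. By \eqref{E:lifts}, for every shift $s$ and every $\beta\in B_n^0$,
\[
 |r_n(s\beta)-r_n(\beta)|\le nL\|\hat s\|+\frac{|q|}{\tau}|R(\hat s)|\le L+O(1/n).
\]
Finally, let $b$ be the lift of $\beta_n(\phi)$ used in the proof of Theorem~\ref{T:main}. By \eqref{E:close} and \eqref{E:R},
\[
 \frac{r_n(\beta_n(\phi))}{n}=\lim_{\eps\to0}\rho(\Phi_\eps(\psi))-\frac{q}{n\tau}R(b)=\rho(\phi)+O(n^{-1/2}).
\]
This completes the proof. \qed

\end{document}
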